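\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}

\title{Absorbing sets for plane sections of triply periodic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study Novikov's problem on the plane sections of a triply periodic surface. We prove that for every smooth surface, of any genus and with any symmetries, the directions with chaotic sections form a null set. This is the measure form of a conjecture of Novikov and Maltsev. For one particular polyhedron it amounts to the existence of an absorbing set for the fully subtractive algorithm.
\end{abstract}

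\section{Introduction}

A subtractive algorithm need not be ergodic: almost every orbit may fall into an absorbing set. Meester and Nowicki \cite{mn} and Kraaikamp and Meester \cite{km} proved this for the fully subtractive algorithm, which they met in a percolation problem. Miernowski and Nogueira \cite{mino} proved it for Schweiger's maps $T_{a,b}$. In three variables the points which escape absorption form the Rauzy gasket, and the argument that it is null goes back to Yoccoz \cite{levitt}. That statement is a special case of a geometric question, for which no explicit algorithm is available in general.

Let $M\subset\T^3=\R^3/\Z^3$ be a regular level surface of a smooth function and let $\hat M\subset\R^3$ be its preimage. Given $H\in\R^3\setminus\{0\}$, the curves in which the planes orthogonal to $H$ cut $\hat M$ are called \emph{trajectories}. They describe the motion of electrons on a Fermi surface in the magnetic field $H$, and Novikov \cite{novikov} asked for their asymptotic behaviour. We call the pair $(M,H)$ \emph{chaotic} if some trajectory is not contained in a straight strip of finite width. Zorich \cite{zorich} showed that directions close to a rational direction in general position are not chaotic. Dynnikov \cite{d97,d99} constructed chaotic pairs and described the stable regimes. See \cite{dmn} for a survey. The following is stated in \cite[Conjecture 3]{ahs2}, after \cite{malnov}.

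\begin{conj}[Novikov, Maltsev]
For every $M$, the chaotic directions form a subset of the sphere of Hausdorff dimension less than $2$.
\end{conj}

Dynnikov showed that chaotic pairs lie in a set of codimension one, on which a mean Euler characteristic vanishes. So the chaotic directions of a generic surface form a null set. This says nothing when the mean Euler characteristic vanishes identically, as it does if a translation or a central symmetry exchanges the two sides of $M$. One such surface is the skew polyhedron $\{4,6\,|\,4\}$. De Leo and Dynnikov \cite{dd} described its chaotic directions by the Rauzy gasket, and Avila, Hubert and Skripchenko \cite{ahs1} proved the conjecture for it. A measure zero result in the parameter space of centrally symmetric surfaces of genus three is reported in \cite{pr}. We remove all assumptions on the surface.

\begin{thm}\label{surface}
For every $M$, the set of chaotic directions has Lebesgue measure zero.
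\end{thm}

The \emph{height} of $x\in\R^3$ is $\langle H,x\rangle$. We call $(M,H)$ \emph{simple} if the coordinates of $H$ are rationally independent and the critical points of the height on $\hat M$ are nondegenerate and have pairwise distinct heights. Theorem \ref{surface} follows from a statement in which the surface may move with the direction.

\begin{thm}\label{family}
Let $M_H=F_H^{-1}(0)$, where $F_H:\T^3\to\R$ has $0$ as a regular value and depends smoothly on $H$ in an open subset of $\R^3$. The set of $H$ for which $(M_H,H)$ is simple and chaotic is null.
\end{thm}

This allows us to treat all the levels of a function at once.

\begin{thm}\label{function}
Let $F:\T^3\to\R$ be any smooth function. For almost every $H$ there is no regular value $e$ such that $(F^{-1}(e),H)$ is simple and chaotic.
\end{thm}

We do not obtain the bound on the dimension. The role of the absorbing set is played by the directions for which a new closed trajectory appears. As in \cite{mino}, we show that a definite proportion of directions is absorbed at infinitely many scales. Since the surface is given, its saddles cannot be moved to create a closed trajectory, and we have to find one by changing the direction alone.

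Section 2 illustrates the mechanism and Section 3 fixes the notation. In Section 4 we use the topology of the plane to attach a basis of $\Z^3$ to suitable scales. In Section 5 we show that such scales are frequent. Section 6 produces closed trajectories in the absence of a resonance, and Section 7 shows that resonances are rare. The theorems are proved in Section 8. The last section lists what remains open.

\section{An example}

Take $H=p\in\Z^3$ primitive, so that the planes project to a circle of tori in $\T^3$. Give a saddle $z$ of the height function the sign $\epsilon(z)$ of $\langle\nabla F(z),H\rangle$, where $M=F^{-1}(0)$. When the plane moves up through $z$, the section of $\{F>0\}$ gains or loses a bridge, and its Euler characteristic changes by $-\epsilon(z)$. A region of a torus bounded by noncontractible curves is a union of annuli. So if the signs on some level do not cancel, there is a closed trajectory just above or just below that level. This certainly happens when
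\[
\sum_z\epsilon(z)\,e^{2\pi i\langle p,z\rangle}\neq0,
\]
the sum being over the saddles of $M$.

The closed trajectory survives a small change of direction. How small the change must be depends on the shape of the trajectory, and long trajectories may be very eccentric. We shall therefore move $H$ along a line, and measure the approximation by $p$ in a basis which is adapted to the trajectories.

\section{Notation and first remarks}

Until Section 8 we are in the setting of Theorem \ref{family}. For standard facts on interval exchanges and flat surfaces we refer to \cite{flat}.

\medskip\noindent\textbf{Minimal components.}
If $(M_H,H)$ is simple, each saddle connection is a loop which lifts to a closed loop in $\R^3$, and one of its sides is bordered by closed trajectories. The unbounded trajectories project into finitely many minimal components of the foliation of $M_H$. Such a component $\Sigma$ is bounded by saddle loops. These loops persist when $H$ changes slightly, so $\Sigma$ extends to a family $\Sigma_H$, with $H$ in a ball $U$. Countably many such families account for all the minimal components of all simple pairs.

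If $H_1(\Sigma)\to\Z^3$ has rank at most $2$, each component of the preimage $\hat\Sigma$ stays near an integral plane, and its trajectories lie in strips. So we fix a family of rank $3$ and put
\[
E=\{H\in U:(M_H,H)\text{ is simple and }\Sigma_H\text{ is minimal}\}.
\]
We must show that $E$ is null. \emph{We assume that it is not.} Choose a compact set $E_0\subset E$ of positive measure whose points have algebraically independent coordinates. We may take $U$ to be a small ball centred at a point of $E_0$. The letters $C,c$ denote positive constants which do not depend on $H$ or on the scale. Lebesgue measure is written $|\cdot|$.

From now on \emph{saddle} means a saddle of $\Sigma_H$ which carries no loop, or a lift of one. There are $k\geq1$ of them modulo $\Z^3$, since the rank is $3$. Collapse each boundary loop to a regular point. The return map to a transversal is then an interval exchange, whose permutation is constant on $U$ and whose lengths are differences of heights of saddles. Suspending it gives a translation surface $X_H$ with a fixed triangulation by saddle connections. Its \emph{leaves} are the trajectories. The segments in the other direction are called \emph{transversals}, and their length is their variation in height. We identify the $\Z^3$-cover $\hat X_H$ with $\hat\Sigma_H$ outside the loops.

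\medskip\noindent\textbf{Stars and segments.}
The \emph{$\delta$-star} of a saddle is the union of the four transversals of length $\delta$ issuing from it. A \emph{$\delta$-segment} is an arc of a leaf between two consecutive visits to $\delta$-stars. For $H\in E$ the $\delta$-segments of $X_H$ form at most $C$ rectangles of parallel segments, because the return map to the stars is discontinuous only at the leaves through a saddle or a tip. Put $\delta_j=2^{-j}\delta_0$, with $\delta_0$ small and fixed. After shrinking $U$, the $\delta_0$-segments have bounded length.

Let $\xi$ be one of the three coordinate vectors, and put $u=H\times\xi\neq0$. This vector is constant along the lines $H+t\xi$. Let $\sigma(\delta)$ be $1$ plus the largest oscillation of $\langle\xi,\cdot\rangle$ along a $\delta$-segment, and let $\sigma_j=\sigma(\delta_j)$. The sequence $\sigma_j$ is nondecreasing. Three facts follow directly from the description by finitely many triangles or flow boxes.
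\begin{itemize}
\item[(F1)] Two points of $\hat\Sigma_H$ at a small distance $\varepsilon$ in $\R^3$ are joined in $\hat X_H$ by a path of length at most $C$ in the direction of the leaves and at most $C\varepsilon$ in the transverse direction.
\item[(F2)] Suppose that an arc of a leaf avoids the $\delta$-stars and that $\langle\xi,\cdot\rangle$ oscillates on it by at most $\sigma$, where $\sigma\geq1$. For $|t|\leq c\delta/\sigma$, an arc of a leaf for $H+t\xi$ passes the same saddles on the same sides. Its transverse distances to them change by at most $C\sigma|t|$.
\item[(F3)] Some $\delta$-segment has diameter at least $c\delta^{-1/2}$ in $\R^3$.
\end{itemize}
For (F3), note that the rectangles have total width at most $C\delta$, so one of them has length at least $c/\delta$. On the other hand a disc of radius $\rho\geq1$ in a plane contains length at most $C\rho^2$.

\medskip\noindent\textbf{Differences of saddles.}
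Fix representatives $z_1,\dots,z_k$ of the saddles and let $e_1,\dots,e_k$ be the basis of $\R^k$. The \emph{difference} of two saddles is
\[
[z_i+v,\,z_{i'}+v']=(v'-v,\;e_{i'}-e_i)\in\Z^3\oplus\Z^k .
\]
Differences generate a lattice $W_\Z\supset\Z^3$ in a space $W\supset\R^3$ of dimension $k+2$. Define linear forms on $W$ by
\[
a([z,z'])=\langle H,z'-z\rangle,\qquad b=\frac{d}{dt}\,a_{H+t\xi}\Big|_{t=0}.
\]
On $\R^3$ they are $\langle H,\cdot\rangle$ and $\langle\xi,\cdot\rangle$. For a difference $d$ with first component $v$, the quantity $a_H(d)-\langle H,v\rangle$ is one of finitely many smooth functions of $H$. For $H\in E$ the form $a$ does not vanish on the difference of two distinct saddles.

The saddles at the two ends of a $\delta_j$-segment have a difference, called its \emph{connection}. The saddles of $X_H$ and the rectangles form a graph with at most $C$ edges. By minimality it is connected and its cycles generate the image of $H_1(\Sigma)$. Hence the symmetric convex hull of the connections is the unit ball of a norm $\|\cdot\|_j$ on $W$. We have
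\begin{equation}\label{ab}
|a|\leq2\delta_j\|\cdot\|_j,\qquad|b|\leq C\sigma_j\|\cdot\|_j .
\end{equation}

\medskip\noindent\textbf{Cylinders.}
A maximal flat cylinder of $X_H$ has a class $\nu\in\Z^3$, a \emph{drift} $\lambda=|a(\nu)|$ and a \emph{width} $w$, which is the length of a transversal crossing it. For $H\in E$ the drift is positive. A leaf then crosses the cylinder in about $w/\lambda$ turns, moving sideways by $\lambda$ at each turn. A $\delta$-segment is \emph{$K$-sparse} if its image in $X_H$ meets every transversal of length $\delta$ at most $K$ times. We always take $K\geq100$.

\begin{lemma}\label{cyl}
Let $H\in E$. In \emph{(3)} it is enough that $H\in U$.
\begin{itemize}
\item[(1)] A $\delta$-segment which is not $K$-sparse lies in a cylinder with $w\geq\delta$ and $\lambda\leq2\delta/K$.
\item[(2)] If $w\geq50\lambda$, then $|b(\nu)|w/\lambda$ and the oscillation of $\langle\xi,\cdot\rangle$ along a leaf crossing the cylinder are at most $C\sigma(w/5)$.
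\item[(3)] At most $C$ cylinders satisfy $100\lambda\leq\delta\leq w$, for any given $\delta$.
\item[(4)] For $K$ large and $n\geq\log K$, at most $Cn/\log K$ cylinders satisfy $w\geq\delta_n$ and $w\geq K\lambda/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Two crossings of a transversal are at distance at most $\delta/10$. The arc between them can be slid by $\delta$ to either side, so it lies in a cylinder. A leaf can leave this cylinder only by passing within $\lambda$ of a saddle, so the whole segment lies in it. Consecutive crossings of a transversal inside the cylinder are $\lambda$ apart, which gives the bound.

(2) The middle half of the crossing avoids the $w/5$-stars and makes at least $25$ turns. Every turn is, up to a bounded error, a translate of any other by a multiple of $\nu$.

(3) A leaf through the core of such a cylinder stays inside it until it meets a $\delta/4$-star. If the cores of two such cylinders met, a closed up turn of one would lie in the other, and the cylinders would coincide. So the cores are disjoint, and the genus bounds their number.

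(4) Each of these cylinders satisfies (3) with $\delta=\delta_j$ for at least $\log_2K-C$ values of $j$ in $[-C,\,n+\log_2K]$.
\end{proof}

\section{Topology of plane sections}

In this section $H\in E_0$, and $\pi$ is the orthogonal projection onto $H^\perp$. Constants may depend on $K$. For a $\delta$-segment $P$ in $\hat X_H$, let $P^+$ be the union of $P$ and the $K\delta$-stars which it meets.

\begin{lemma}\label{overlap}
Let $P,P'$ be $K$-sparse $\delta$-segments. There are at most $C$ vectors $v\in\Z^3$ such that the heights of $P$ and $P'+v$ differ by at most $K\delta$ and $\pi(P^+)$ meets $\pi(P'^++v)$.
\end{lemma}

\begin{proof}
Sparse segments have length at most $C/\delta$, so we may assume that $\delta$ is small. Extend both segments by a bounded length. By (F1), either they meet the $C\delta$-star of the same saddle, or they are joined by a transversal of length at most $C\delta$. In the second case, slide this transversal along the leaves until it hits a saddle or reaches an end of one of the segments. Again both meet the $C\delta$-star of the same saddle. By sparsity each of them meets at most $C$ such stars, and the two visits determine $v$.
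\end{proof}

We use the following construction twice. Let $Y\subset\hat\Sigma_H$ be compact and connected, and suppose that it meets $Y+m_1$ and $Y+m_2$, where $m_1,m_2\in\Z^3$ are independent. Put $\Lambda=\Z m_1+\Z m_2$. For $T\geq|a(m_1)|+|a(m_2)|$, the set
\begin{equation}\label{line}
\mathcal L(T)=\bigcup_{v\in\Lambda,\ |a(v)|\leq T}\pi(Y+v)
\end{equation}
is connected. It stays at a bounded distance from the line $\R\Lambda\cap H^\perp$ and goes to both of its ends.

\begin{lemma}\label{basis}
Suppose that all $\delta_j$-segments are $K$-sparse. Then $\|\cdot\|_j$ is within a factor $C$ of the supremum norm in some basis of $W_\Z$. This basis consists of a basis of $\Z^3$ and of differences $[z_1,z_i+v_i]$, $2\leq i\leq k$.
\end{lemma}

\begin{proof}
Among the classes of simple cycles in the graph of rectangles, choose $m_1,m_2,m_3$ with the largest determinant. The class of every simple cycle has coordinates at most $1$ in this triple. It is enough to bound the index of the lattice which they span. Indeed, a spanning tree then provides the remaining basis vectors, all connections have bounded coordinates, and all basis vectors have bounded norm.

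Let $Y$ be a connected union of at most $C$ sets $P^+$ containing $z_1$ and the three points $z_1+m_i$. Form the sets $\mathcal L_{12}$ and $\mathcal L_{13}$ as in \eqref{line}, from $(m_1,m_2)$ and $(m_1,m_3)$, with $T=C\delta_j$. They follow different lines, because $a(m_1)\neq0$. So any translate of one meets the other.

Given $v\in\Z^3$, subtract a multiple of $m_1$ so that $|a(v)|\leq C\delta_j$. Since $\mathcal L_{13}+\pi(v)$ meets $\mathcal L_{12}$, some vector $v'$ congruent to $v$ modulo $m_1,m_2,m_3$ satisfies $|a(v')|\leq C\delta_j$ and $\pi(Y+v')\cap\pi(Y)\neq\emptyset$. By Lemma \ref{overlap} there are at most $C$ such vectors.
\end{proof}

The next lemma says that a sparse segment with two independent returns excludes long cylinders at its own scale.

\begin{lemma}\label{nocyl}
For every $K$ there is $N$ with the following property. Let $P$ be a $K$-sparse $\delta$-segment. Suppose that for $i=1,2$ it meets the $K\delta$-stars of two saddles with difference $m_i\in\Z^3$, and that
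\begin{equation}\label{wide}
|a(m_1)b(m_2)-a(m_2)b(m_1)|\geq\delta\,\sigma(\delta)/K .
\end{equation}
Then no cylinder has $w\geq N\delta$ and $\lambda\leq\delta/N$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is such a cylinder, with class $\nu\neq0$. Widths are bounded, so $\delta$ is small. By Lemma \ref{cyl}(2), $|b(\nu)|\leq C\sigma(\delta)/N^2$. We also have $|a(m_i)|\leq2K\delta$ and $|b(m_i)|\leq C\sigma(\delta)$. Suppose that $q\nu=q_1m_1+q_2m_2$ with $0<q\leq\sqrt N$. Applying $a$ and $b$ and using \eqref{wide} gives $|q_i|\leq C/\sqrt N<1$, which is absurd. So these multiples of $\nu$ are distinct modulo $\Lambda=\Z m_1+\Z m_2$.

Form the sets \eqref{line} with $Y=P^+$, and put $\mathcal L=\mathcal L(10K\delta)$. By Lemma \ref{overlap} there is a multiple $\nu'=q\nu$, with $1\leq q\leq C$, such that $\mathcal L+\pi(\nu')$ is disjoint from $\mathcal L$. Choose in $\mathcal L(4K\delta)$ a simple curve $\ell$ going to both ends. The vector $\pi(\nu')$ is not parallel to the direction of $\mathcal L$. Otherwise, with $p=m_1\times m_2$, we would have the algebraic relation $\langle\nu,p\rangle|H|^2=\langle\nu,H\rangle\langle p,H\rangle$. Hence the curves $\ell+s\pi(\nu')$, $s\in\Z$, cut the plane into consecutive bands. Let $\phi(y)\in\Z$ be the index of the band containing $\pi(y)$, so that $\phi(y+\nu')=\phi(y)+1$.

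Choose $v_0\in\Lambda$ with $\delta\leq a(v_0)\leq2\delta$. The curves $\ell\pm\pi(v_0)$ lie in the connected set $\mathcal L$, and so between $\ell-\pi(\nu')$ and $\ell+\pi(\nu')$. Therefore $|\phi(y\pm v_0)-\phi(y)|\leq1$.

Take a point on a lift of the core of $Z$. Among its translates by $\Z v_0+\Z\nu'$ whose height is within $2\delta$ of that of $P$, let $y$ minimise $|\phi|$. Then $|\phi(y)|\leq1$. Otherwise we could translate by $\pm2\nu'$, correct the height by at most one $v_0$, and decrease $|\phi|$. So the lift of the core from $y-2\nu'$ to $y+2\nu'$ crosses $\ell$ in projection. One of its points is then within $C\delta$ of some $P^++v$.

By (F1), $P+v$ passes within transverse distance $C\delta$ of the core. As $w\geq N\delta$, it goes on spiralling in $Z$ and crosses a transversal of length $\delta$ at least $N-1$ times. This contradicts sparsity when $N$ is large.
\end{proof}

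We call the scale $j$ \emph{$K$-good} for $H$ if all $\delta_j$-segments are $K$-sparse and $\|u\|_j\geq\delta_j\sigma_j/K$. The scale $0$ is good when $K$ is large. In any basis of $\Z^3$, the coordinates of $u$ are, up to sign, the minors of the pair of forms $(a,b)$. So \eqref{ab} and Lemma \ref{basis} show that $\|u\|_j\asymp\delta_j\sigma_j$ at a good scale. Put
\[
\tau_j=\frac1{\delta_j\sigma_j},\qquad r_j=\frac{\delta_j}{\sigma_j}.
\]
By the Hahn--Banach theorem there is a linear form $g_j$ on $W$ with
\begin{equation}\label{g}
g_j(u)=1,\qquad|g_j|\leq C\tau_j\|\cdot\|_j .
\end{equation}
The forms $a/\delta_j$, $b/\sigma_j$, $g_j/\tau_j$ are bounded and have determinant $\pm1$ on $\R^3$. They are thus coordinates on $\R^3$ whose supremum norm is comparable to $\|\cdot\|_j$. If $d$ is the sum of a difference and a vector of $\R^3$, it follows that
\begin{equation}\label{coord}
\|d\|_j\leq C\Big(1+\frac{|a(d)|}{\delta_j}+\frac{|b(d)|}{\sigma_j}+\frac{|g_j(d)|}{\tau_j}\Big).
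\end{equation}

\begin{lemma}\label{compare}
Suppose that all $\delta_j$-segments for $H$ are $K$-sparse.
\begin{itemize}
\item[(1)] For $i\leq j$ we have $\|\cdot\|_i\leq C2^{j-i}\|\cdot\|_j$ and $\sigma_j\leq C2^{j-i}\sigma_i$. Moreover $\|\cdot\|_j\leq C'\|\cdot\|_i$, where $C'$ depends only on $K$ and $j-i$.
\item[(2)] Let $|t|\leq cr_j$. Every leaf for $H+t\xi$ is a succession of $2\delta_j$-segments, and their connections have $\|\cdot\|_j$-norm at most $C$.
\item[(3)] If in addition $H+t\xi\in E_0$ and $j$ is $K$-good for both points, then their norms $\|\cdot\|_j$ are comparable, and so are their numbers $\sigma_j$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) A $\delta_j$-segment meets the $\delta_i$-stars at most $C2^{j-i}$ times. This gives the first two inequalities. The $\delta_i$-segments are $2^{j-i}K$-sparse, so Lemma \ref{basis} applies at both scales. The matrix relating the two bases is bounded and unimodular, so its inverse is bounded.

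(2) Consider an arc for $H+t\xi$ which avoids the $2\delta_j$-stars. Apply (F2) to a subarc of oscillation at most $C\sigma_j$. It becomes an arc for $H$ which avoids the $\delta_j$-stars, so its oscillation is at most $\sigma_j$ plus a bounded error. Hence the whole arc corresponds to a part of a $\delta_j$-segment for $H$. The ends of this part lie on $4\delta_j$-stars. The connection is thus a sum of at most $C$ connections of scale $j-2$, and (1) applies.

(3) By (2) and (1), one norm is bounded by a multiple of the other. Unimodularity gives the converse. Finally $\delta_j\sigma_j\asymp\|u\|_j$ at both points, with the same $u$.
\end{proof}

\section{Growth of the segments}

Put $x_j=\log_2(\sigma_j/\sigma_{j-1})\geq0$. We first show that these increments are uniformly integrable. The covering argument is in the spirit of \cite{kms}.

\begin{lemma}\label{tail}
For all $j\geq1$ and $J\geq1$ we have $|\{H\in E_0:\sigma_j\geq J\sigma_{j-1}\}|\leq C/J$.
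\end{lemma}

\begin{proof}
We may assume that $J$ is large, and we work on one line in the direction $\xi$. Let $H$ be in the set, and let $P$ be a $\delta_j$-segment with the largest oscillation. It meets the $\delta_{j-1}$-stars at least $cJ$ times. By Lemma \ref{cyl}(1) it lies in a cylinder with $w\geq\delta_j$ and $\lambda\leq C\delta_j/J$. By Lemma \ref{cyl}(2), $w\leq5\delta_{j-1}$.

Since $w\geq\delta_j$, one turn meets the $\delta_{j-1}$-stars at most $C$ times, so its oscillation is at most $C\sigma_{j-1}$. Consequently $|b(\nu)|\leq C\sigma_{j-1}$ and
\[
J\sigma_{j-1}\leq\sigma_j\leq C\sigma_{j-1}+C|b(\nu)|\,\delta_j/\lambda .
\]
So $H$ is within $Cr_{j-1}/J$ of the point $H_\nu$ of the line at which $a(\nu)=0$. Apply (F2) to one turn near the core. On the interval of radius $cr_{j-1}$ about $H_\nu$ the cylinder persists, with width at least $\delta_j/2$ and drift at most $\delta_j/200$.

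For each of the points $H_\nu$ keep one such interval, of at least half the largest radius that occurs. Distinct points correspond to distinct cylinders. By Lemma \ref{cyl}(3) these intervals have bounded multiplicity, and hence bounded total length. The set is covered by the concentric intervals obtained by scaling them by $C/J$.
\end{proof}

Given $K$, call the step $j$ \emph{regular} if both $j-1$ and $j$ are $K$-good. For $i<f$ put
\[
\Psi(i,f)=\prod_{i<j\leq f,\ j\text{ irregular}}\frac{\sigma_j}{\sigma_{j-1}} .
\]
We call $f$ a \emph{hyperbolic time} of $H$ if
\begin{equation}\label{hyp}
\sigma_f/\sigma_i\geq2^{(f-i)/8}\,\Psi(i,f)^4\qquad\text{for all }0\leq i<f .
\end{equation}
Taking $i=f-1$ shows that a hyperbolic time is a good scale.

\begin{prop}\label{pliss}
There are $K$, $\theta>0$ and a coordinate vector $\xi$ such that, for infinitely many $f$, the set of $H\in E_0$ for which $f$ is a hyperbolic time has measure at least $\theta$.
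\end{prop}

\begin{proof}
Let $n$ be large. By (F3), for one choice of $\xi$ we have $\sum_{j\leq n}x_j\geq n/2-C$ on a third of $E_0$. By Lemma \ref{tail} and Markov's inequality, on a sixth of $E_0$ we have in addition $\sum_{j\leq n}2^{x_j/2}\leq Cn$. Fix such an $H$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{ui}
\sum_{j\in I}x_j\leq C\sqrt{n\,\#I}\qquad\text{for every }I\subset\{1,\dots,n\}.
\end{equation}

We claim that for a suitable $K$ the irregular steps contribute at most $n/20$ to $\sum x_j$. Divide the steps into blocks $(j-l,j]$, with $j$ a multiple of $l$. Let $C_0$ be a large constant. We choose $l,K_1,L,K_2$ in this order, and discard four kinds of blocks. The growth in each kind will be at most $n/100$.

\begin{itemize}
\item[(a)] Blocks with $\sigma_j\leq C_0\sigma_{j-l}$. Their growth is at most $(n/l)\log_2C_0$. This fixes $l$.
\item[(b)] Blocks for which some cylinder has $\delta_j\leq w\leq5\delta_{j-l}$ and $w\geq K_1\lambda/2$. By Lemma \ref{cyl}(4) they contain at most $Cln/\log K_1$ steps. In view of \eqref{ui}, this fixes $K_1$.
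\item[(c)] Blocks with $j\leq L$ or $\sigma_{j-l}\leq Q\sigma_{j-L}$, where $Q=C_02^lK_1$. Consider an interval of $L/2$ steps, and leave out the last such block in it. The others have total growth at most $\log_2Q$. The blocks left out contain a proportion $O(l/L)$ of the steps. This fixes $L$.
\item[(d)] Blocks for which some cylinder has $\delta_j\leq w\leq N\delta_j$ and $w\geq K_2\lambda/2$. Here $N$ is specified below and depends only on $l,K_1,L$. As in (b), this fixes $K_2\geq2N$.
\end{itemize}

Consider a remaining block, and a $\delta_j$-segment $P$ with the largest oscillation. It is $K_1$-sparse. Otherwise it would lie in a cylinder, with $w>5\delta_{j-l}$ by (b), and Lemma \ref{cyl}(2) would contradict (a). In particular $\sigma_j\leq CK_12^l\sigma_{j-l}$.

Between consecutive visits of $P$ to the $\delta_{j-l}$-stars, $\langle\xi,\cdot\rangle$ changes by at most $\sigma_{j-l}$. By (a) there are $k+1$ visits which are pairwise $C\sigma_{j-l}$ apart in this coordinate. Two of them are at the same saddle of $X_H$. They give $m_1\in\Z^3$ with
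\[
|a(m_1)|\leq2\delta_{j-l},\qquad|b(m_1)|\geq\sigma_{j-l}.
\]
By (c), $P$ visits the $\delta_{j-L}$-stars more than $8kK_1$ times. Among the first $8kK_1$ visits, more than $K_1$ are on the same transversal of one star. By sparsity two of these are at least $\delta_j$ apart. They give $m_2\in\Z^3$ with
\[
|a(m_2)|\geq\delta_j,\qquad|b(m_2)|\leq CK_1\sigma_{j-L}\leq CK_1\sigma_{j-l}/Q .
\]
For $C_0$ large we obtain
\begin{equation}\label{det}
|\det(m_1,m_2,u)|=|a(m_1)b(m_2)-a(m_2)b(m_1)|\geq\delta_j\sigma_{j-l}/2 .
\end{equation}

So Lemma \ref{nocyl} applies, with a constant depending only on $l,K_1,L$. We take for $N$ the number which it provides. By (d) and Lemma \ref{cyl}(1), all $\delta_j$-segments are then $K_2$-sparse. The vectors $m_1,m_2$ are sums of boundedly many connections of scales $j-l$ and $j-L$, so their $\|\cdot\|_j$-norms are bounded by Lemma \ref{compare}(1). Now \eqref{det} and Lemma \ref{basis} give $\|u\|_j\geq c\delta_j\sigma_j$. By Lemma \ref{compare}(1), all scales from $j-l$ to $j$ are $K$-good for some $K$ independent of $n$ and $H$. This proves the claim.

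Put $y_j=x_j$ for regular steps and $y_j=-3x_j$ otherwise. These numbers are at most some constant $C_1$, by Lemma \ref{compare}(1), and their sum is at least $n/4$. By Pliss' lemma \cite{pliss}, at least $n/(8C_1)$ indices $f\leq n$ satisfy $\sum_{i<j\leq f}y_j\geq(f-i)/8$ for all $i<f$. This is \eqref{hyp}. Integrating over $H$ and letting $n\to\infty$ gives the result.
\end{proof}

From now on $K$ and $\xi$ are fixed, and constants may depend on them.

\section{Dynamics near a rational direction}

Let $R\geq A\geq1$. We call a good scale $f$ \emph{resonant} for $H$ if the difference $d$ of some pair of distinct saddles satisfies
\begin{equation}\label{res}
|a(d)|\leq\frac AR\,\delta_f,\qquad|b(d)|\leq\frac AR\,\sigma_f,\qquad\|d\|_f\leq AR .
\end{equation}
The two saddles may be translates of one another.

\begin{prop}\label{hole}
There is $A$ such that the following holds for every $R\geq A$ and all large $f$. If $f$ is good and not resonant for $H\in E_0$, then $X_{H+t\xi}$ has a closed leaf for all $t$ in a subinterval of $[-cr_f,cr_f]$ of length at least $cr_f/R^2$.
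\end{prop}

\begin{proof}
We omit the index $f$ and write $\bar a=a/\delta$, $\bar b=b/\sigma$, $\bar g=g/\tau$. Give each saddle $z$ the position $y(z)\in\R^3$ at which these three forms take the same values as on $[z_1,z]$. Then $y(z+v)=y(z)+v$. We measure positions with the Euclidean norm of the coordinates $\bar a,\bar b,\bar g$. The proof uses a small constant $\eta$, which is chosen before $A$.

\medskip\noindent\emph{Step 1: a rational direction.}
Write linear forms on $\R^3$ as $p=\alpha\bar a+\beta\bar b+\gamma\bar g$. We claim that some integral form $p$ satisfies
\begin{equation}\label{p}
R\leq\alpha\leq2R,\quad|\beta|\leq\eta R,\quad|\gamma|\leq\eta/R,\quad|S(p)|\geq\tfrac12,
\end{equation}
where $S(p)=\sum_{i=1}^k\epsilon(z_i)e^{2\pi\mathrm i\,p(y(z_i))}$.

Let $\varphi(p)=\varphi_0(\alpha/R,\beta/R,\gamma R)$, where $\varphi_0\geq0$ is smooth, nonzero and supported in $[1,2]\times[-\eta,\eta]^2$. Put $|y|_*=\max(R|\bar a(y)|,R|\bar b(y)|,|\bar g(y)|/R)$. The Fourier transform satisfies $|\hat\varphi(y)|\leq C_\eta\hat\varphi(0)|y|_*^{-4}$. Since $f$ is not resonant, \eqref{coord} shows that the positions of distinct saddles are $cA$-separated for $|\cdot|_*$. Poisson summation therefore gives
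\[
\sum_p\varphi(p)=\big(1+O_\eta(A^{-4})\big)\hat\varphi(0),\qquad
\sum_p\varphi(p)|S(p)|^2=\big(k+O_\eta(A^{-4})\big)\hat\varphi(0).
\]
For $A$ large the claim follows.

\medskip\noindent\emph{Step 2: a level whose signs do not cancel.}
By the pigeonhole principle there is $\kappa\in[c,1/100]$, with $c$ depending only on $k$, such that no two of the points $p(y(z_i))\in\R/\Z$ have their distance in $(\kappa/100k,\kappa]$. These points thus fall into well separated groups. If the signs cancelled in each group, we would have $|S(p)|<1/2$. So there is a saddle $z_0$ with the following property. Put $\ell(z)=p(y(z)-y(z_0))$ and
\[
\mathcal V_\infty=\{z:|\ell(z)|\leq\kappa/100\}.
\]
Then $|\ell(z)|\geq\kappa$ for all other saddles. The set $\mathcal V_\infty$ consists of at most $k$ orbits of the lattice $\Z^3\cap\ker p$, and the signs of these orbits have a nonzero sum.

Let $\mathcal V$ be the set of $z\in\mathcal V_\infty$ with $|y(z)-y(z_0)|\leq\rho$, where $\rho=C_2R$. The lattice $\Z^3\cap\ker p$ has a fundamental domain of diameter at most $CR$, and each orbit lies within distance $C$ of the plane $y(z_0)+\ker p$. So each orbit has $N_0(1+O(1/C_2))$ points in $\mathcal V$, for a number $N_0$ common to all of them. For $C_2$ large,
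\begin{equation}\label{charge}
\Big|\sum_{z\in\mathcal V}\epsilon(z)\Big|\geq N_0/2,
\end{equation}
while only $O(N_0/C_2)$ points of $\mathcal V$ lie within $CR$ of the sphere of radius $\rho$.

\medskip\noindent\emph{Step 3: the trajectories at this level.}
Let $|t/r-\beta/\alpha|\leq\eta/R^2$. These values of $t$ form the required interval. We now use the direction $H+t\xi$, and measure heights from $z_0$ in the unit $h=\delta/\alpha$. For a difference $d$ we have $a_{H+t\xi}(d)=a(d)+t\,b(d)+O(t^2)$. By \eqref{p}, a saddle with $|y(z)-y(z_0)|\leq2\rho$ has height
\[
\ell(z)+O(\eta\rho/R)+O(R\delta).
\]
Choose $\eta$ small and $f$ large, so that the error is at most $\kappa/100$. In this region the saddles of $\mathcal V_\infty$ have heights at most $\kappa/50$ in absolute value, and the others have heights at least $0.9\kappa$ in absolute value. Let $\Pi_\pm$ be planes at heights close to $\pm\kappa/2$ which contain no critical point. Their trajectories run parallel, except where they pass a saddle of $\mathcal V_\infty$, that is, meet its $\kappa h$-star.

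Follow a trajectory in $\Pi_-$ from a saddle $z\in\mathcal V$. We claim that it passes another saddle of $\mathcal V_\infty$ within $CR$ visits to $2\delta$-stars. By Lemma \ref{compare}(2) it stays within distance $CR$ of $y(z)$ during that time. The saddles visited have $|\ell|\leq5R$, so $\ell$ takes at most $CR$ values on them. If the claim failed, two visits would be on transversals which differ by some $\nu\in\Z^3\cap\ker p$. Their saddles differ in height by at most $\kappa/50$. Translate by $\nu$ the arc from $z$ to the first of these visits, and slide it back to $\Pi_-$. It meets no saddle while sliding, and it becomes an arc of our trajectory which ends at the second visit. This arc starts at $z+\nu\in\mathcal V_\infty$, which is a contradiction.

\medskip\noindent\emph{Step 4: a closed trajectory.}
Let $\Omega$ be the intersection of $\{F_{H+t\xi}>0\}$ with a very large disc in $\Pi_-$. Obtain $\Omega'$ from it by reconnecting the boundary at each saddle of $\mathcal V$ as it is connected in $\Pi_+$. By \eqref{charge}, the Euler characteristics of $\Omega$ and $\Omega'$ differ by at least $N_0/2$. Each boundary curve contributes $\pm1$ to the Euler characteristic, and the curves which pass no saddle of $\mathcal V$ contribute equally to both. So for one of the two regions at least $N_0/4$ boundary curves pass through $\mathcal V$.

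At most two curves pass each saddle. Hence, for $C_2$ large, one of these curves passes no saddle of $\mathcal V$ within $CR$ of the sphere. By Step 3 it consists entirely of arcs between saddles of $\mathcal V$. It is therefore a closed trajectory in $\Pi_-$, or is parallel to a closed trajectory in $\Pi_+$. In both cases we have found a closed leaf of $X_{H+t\xi}$.
\end{proof}

\section{Resonant directions}

The basis at the scale $f$ depends on $H$, so we cannot estimate the probability of \eqref{res} directly. We go back to the scale at which $|b(d)|$ was comparable to $\sigma_i$. There $a(d)$ still varies freely along the line.

\begin{prop}\label{rare}
The set of $H\in E_0$ for which $f$ is a hyperbolic time and is resonant has measure at most $CA^3R^{-1/2}+o(1)$ as $f\to\infty$. The constant $C$ does not depend on $A$ or $R$.
\end{prop}

\begin{proof}
Let $H$ be such a point and let $d$ satisfy \eqref{res}. Let $i<f$ be the last good scale with $\sigma_i\leq|b(d)|$. If there is none, put $i=0$. Write $m=f-i$ and $\Psi=\Psi(i,f)$.

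If $j<j'$ are consecutive good scales in $[i,f]$, then either $j'=j+1$ or all the steps between them are irregular. In both cases $\sigma_{j'}\leq C\Psi\sigma_j$. By \eqref{hyp} and Lemma \ref{compare}(1),
\begin{equation}\label{psi}
2^{m/8}\Psi^4\leq\sigma_f/\sigma_i\leq C2^m,\qquad|b(d)|\leq C\Psi\sigma_i .
\end{equation}

\medskip\noindent\emph{The size of $d$ at the scale $i$.}
For $j<j'$ as above we have $|a(d)|\leq\delta_{j'}$ and $|b(d)|\leq\sigma_{j'}$. So $d-g_{j'}(d)u$ has bounded $\|\cdot\|_{j'}$-norm, by \eqref{coord}. Applying $g_j$ to it, and using \eqref{g} and Lemma \ref{compare}(1), we get
\[
|g_j(d)-g_{j'}(d)|\leq C\tau_j2^{j'-j}=C\tau_{j'}\frac{\sigma_{j'}}{\sigma_j}\leq C\Psi\tau_f .
\]
The last step uses $\tau_{j'}\leq C\tau_f$, which also follows from Lemma \ref{compare}(1). Since $|g_f(d)|\leq CAR\,\tau_f$, summation gives
\begin{equation}\label{gi}
|g_i(d)|\leq C\tau_f(AR+m\Psi).
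\end{equation}

\medskip\noindent\emph{The case $|b(d)|\geq\sigma_i$.}
Define $q\geq0$ by $2^q\leq|b(d)|/\sigma_i<2^{q+1}$. By \eqref{psi}, $2^q\leq C2^{m/4}$. By \eqref{res} and \eqref{psi},
\[
|b(d)|/\sigma_f\leq\min\big(A/R,\ C2^{-m/8}\Psi^{-3}\big).
\]
Use the geometric mean of the two bounds for the term $AR$ in \eqref{gi}, and the second bound for the term $m\Psi$. This gives
\[
\delta_f\,|b(d)|\,|g_i(d)|\leq C\Theta,\qquad\text{where }\Theta=A^2R^{1/2}2^{-m/16}.
\]
Hence $|g_i(d)|/\tau_i\leq C\Theta2^{m-q}$. As $2^q\leq C\Theta2^{m-q}$, \eqref{coord} yields
\begin{equation}\label{size}
\|d\|_i\leq C\Theta2^{m-q}.
\end{equation}

Fix $m$, $q$ and a line in the direction $\xi$. Let $B$ be the set of points of the line which have a resonance with these values. Cover $B$, with multiplicity at most two, by intervals of radius $cr_i(H^*)$ centred at points $H^*\in B$. Consider one interval, and use the quantities attached to its centre. By Lemma \ref{compare}(3) and \eqref{size}, the vector $d$ belonging to any point of $B$ in the interval satisfies
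\[
|a(d)|\leq C2^q\delta_i,\qquad|b(d)|\asymp2^q\sigma_i,\qquad\|d\|_i\leq C\Theta2^{m-q}.
\]
By Lemma \ref{basis} and \eqref{coord} there are at most $C4^q\cdot\Theta2^{m-q}$ such differences. For each of them, the derivative of $a(d)$ along the interval has size comparable to $2^q\sigma_i$. So the first inequality of \eqref{res} holds on a set of length at most
\[
C\,\frac AR\,\frac{\delta_f}{2^q\sigma_i}=C\,\frac AR\,2^{-m-q}\,r_i .
\]
Thus $B$ occupies a proportion at most $C\Theta A/R$ of the interval. Integrate over the lines, and sum over $q\leq m/4+C$ and $m\geq1$. The total is at most $CA^3R^{-1/2}$.

\medskip\noindent\emph{The case $|b(d)|<\sigma_i$.}
Here $i=0$. Let $v\in\Z^3$ be the first component of $d$. Then $|\langle\xi,v\rangle|\leq C$. By \eqref{gi}, \eqref{psi} and \eqref{coord},
\[
|v|\leq\rho_f:=CAR\,2^{15f/16}.
\]
For $|v|$ large, the set of $H\in U$ with $|a_H(d)|\leq\delta_f$ has measure at most $C\delta_f/|v|$. The vectors $v$ lie in a slab of bounded width, so the sum of these measures is at most $C\delta_f\rho_f$, which tends to $0$. For each of the finitely many remaining differences, $a_H(d)$ does not vanish on the compact set $E_0$. They do not occur when $f$ is large.
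\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{family}]
We continue to assume that $|E|>0$. Take $K,\theta,\xi$ from Proposition \ref{pliss} and $A$ from Proposition \ref{hole}. Choose $R$ so large that the first term in Proposition \ref{rare} is less than $\theta/4$. For infinitely many $f$, the set $G_f$ of points of $E_0$ for which $f$ is good and not resonant then has measure at least $\theta/2$.

By Proposition \ref{hole}, each point of $G_f$ is the centre of an interval in the direction $\xi$, of radius at most $\delta_f$, in which a proportion $c/R^2$ of the points have a closed leaf. Those points are not in $E_0$. On each line, choose from these intervals a cover of $G_f$ of multiplicity at most two. By Fubini's theorem,
\[
\big|\{H\notin E_0:\operatorname{dist}(H,E_0)\leq\delta_f\}\big|\geq c\theta/R^2
\]
for infinitely many $f$. Since $E_0$ is compact, the left side tends to $0$. This contradiction shows that $E$ is null.
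\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
It is enough to show that $(M,H)$ is simple for almost every $H$. The critical points are nondegenerate for almost every $H$, by Sard's theorem applied to the Gauss map. Near such an $H$, consider two distinct critical points $z(H),z'(H)\in\hat M$. The gradient of the function $\langle H,z'(H)-z(H)\rangle$ is $z'(H)-z(H)$, which is not zero. So this function vanishes only on a null set. There are countably many such pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{function}]
We show that the simple chaotic pairs $(H,e)$ lie on countably many smooth graphs $e=e(H)$. Theorem \ref{family}, applied to each family $F-e(H)$, then gives the result. The relation we use is a form of the vanishing of the mean Euler characteristic, due to Dynnikov \cite{d97,d99}. We recall the argument.

Let $\Sigma$ be a minimal component of rank $3$. Let $\omega=\langle H,dx\rangle$, and let $\vartheta$ be the angle which the oriented trajectory makes with a fixed direction of $H^\perp$. In a disc of radius $\rho$ the trajectories of $\hat\Sigma$ are simple arcs ending on the boundary circle. Each has bounded net turning, and on average over the height there are $O(\rho)$ of them. The area of the disc has order $\rho^2$, so $\int_\Sigma d\vartheta\wedge\omega=0$.

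The integral of $\omega$ over a regular level curve of $\vartheta$ does not depend on the level, so it is zero. Such a curve consists of closed curves and of arcs ending at saddles or on boundary loops. The signed number of ends at each of these is the degree of $\vartheta$ around it. At a saddle $z$ without a loop this degree is $-\epsilon(z)$. Around a boundary loop with saddle $z$ it is $-\epsilon(z)\pm1$, that is, $0$ or $-2\epsilon(z)$. Hence
\[
\sum_zk_z\,\epsilon(z)\,\langle H,z\rangle=\langle H,v\rangle
\]
for some $v\in\Z^3$ and some $k_z\in\{0,1,2\}$, not all zero.

The points $z$ depend smoothly on $(H,e)$, and $\partial_e\langle H,z\rangle=\epsilon(z)|H|/|\nabla F(z)|$. So the left side has positive derivative in $e$. The relation therefore defines a smooth graph, and there are locally countably many such relations.
\end{proof}

\section{Remaining questions}

The Novikov--Maltsev conjecture asks for dimension less than $2$, and we have proved only that the measure is zero. Propositions \ref{pliss} and \ref{rare} give a positive probability of absorption at infinitely many scales. A bound on the dimension would require exponential estimates for the number of such scales.

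Theorem \ref{function} leaves out the directions whose chaotic level is not simple. For a fixed surface the nonsimple directions are negligible. When the level varies with the direction, a special function may have two saddles at the same height for an open set of directions. The difference of these saddles is then a resonance at every small scale, and Proposition \ref{hole} does not apply. We do not know whether chaotic directions of this kind can have positive measure.

\end{document}
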